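\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\E}{\mathcal E}
\newcommand{\I}{\mathcal I}
\newcommand{\K}{\mathcal K}
\newcommand{\LL}{\mathcal L}
\newcommand{\en}{\mathbf e}
\newcommand{\eps}{\varepsilon}
\newcommand{\wick}[1]{\,{:}#1{:}\,}

\title{Global solutions below $L^2$ for the renormalized cubic wave equation on the sphere and the Euclidean space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the renormalized defocusing cubic wave equation on $S^3$ is almost surely globally well-posed for Gaussian data of any Sobolev regularity $\sigma>-1/6$ whose coefficients, in an arbitrary eigenbasis, obey the corresponding power bound. The nonlinear part of the solution grows at most polynomially in time. No invariant measure is used. The proof also applies to $\T^3$, and the Penrose transform carries the solutions to $\R^3$.
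\end{abstract}

\tableofcontents

\section{Introduction}

The purpose of this paper is to take the almost sure global theory of the defocusing cubic wave equation in dimension three below $L^2$. Burq and Tzvetkov \cite{BT14} obtained global solutions on the torus for randomizations of data in $H^\sigma\times H^{\sigma-1}$, $\sigma\ge0$. De Suzzoni \cite{dS} reached the same range on $S^3$, using the special basis of spherical harmonics of Burq and Lebeau \cite{BL}. We reach $\sigma>-1/6$, with any basis.

The data are as follows. Put $\Lambda=(1-\Delta_{S^3})^{1/2}$ and $\Box=\partial_t^2+\Lambda^2$. Let $(e_{n,k})_{n\ge1,\,1\le k\le n^2}$ be \emph{any} real orthonormal basis of $L^2(S^3)$ with $\Lambda e_{n,k}=ne_{n,k}$. Let $a_{n,k},b_{n,k}$ be independent standard Gaussians, and let $\lambda_{n,k},\mu_{n,k}$ be real numbers with
\begin{equation}\label{coef}
|\lambda_{n,k}|+n^{-1}|\mu_{n,k}|\le C_0n^{-\alpha}.
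\end{equation}
Set
$$u_0=\sum_{n,k}\lambda_{n,k}a_{n,k}e_{n,k},\qquad u_1=\sum_{n,k}\mu_{n,k}b_{n,k}e_{n,k},$$
and let $z$ solve $\Box z=0$ with these data. They lie almost surely in $H^\sigma\times H^{\sigma-1}$ for $\sigma<\alpha-3/2$. In the model case $\lambda_{n,k}=n^{-\alpha}$, $\mu_{n,k}=n^{1-\alpha}$, they almost surely fail to do so for $\sigma=\alpha-3/2$.

When $\alpha\le3/2$ the cube has to be renormalized. Let $\Pi_L$ be the projection on the frequencies $n\le L$, let $z^L=\Pi_Lz$, and let $c^L=\EE (z^L)^2$. In the model case $c^L$ is a constant, of size $L^{3-2\alpha}$ if $\alpha<3/2$. Given a deterministic $\phi\in H^1\times L^2$, let $u^L$ be the finite energy solution of
\begin{equation}\label{eqL}
\Box u^L+(u^L)^3-3c^Lu^L=0,\qquad (u^L,\partial_tu^L)|_{t=0}=\Pi_L(u_0,u_1)+\phi .
\end{equation}
It is global by the energy estimate and Gronwall's lemma.

\begin{theorem}\label{main}
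Let $4/3<\alpha\le3/2$ and assume \eqref{coef}. Almost surely, $u^L$ converges in $C([-T,T];H^\sigma(S^3))$ for every $T>0$ and every $\sigma<\alpha-3/2$. The limit is $u=z+Y+\varphi$, where $Y$ is the cubic term of Proposition \ref{objects} and $\varphi$ is the unique solution of \eqref{eqphi} in $C(\R;H^{2/3})\cap L^3_{\rm loc}(\R;L^6)$. Moreover, there are $m=m(\alpha)$ and an almost surely finite $C_\omega$ such that
$$\|u(t)-z(t)\|_{L^6}\le C_\omega(1+|t|)^m\qquad(t\in\R).$$
The same holds on $\T^3$, with $n$ replaced by the eigenvalues of $(1-\Delta_{\T^3})^{1/2}$.
\end{theorem}

The closest earlier result is due to Oh, Pocovnicu and Tzvetkov \cite{OPT}. They solve \eqref{eqL} on $\T^3$ \emph{locally} in time, in the model case with $\alpha>5/4$, and raise the question of extending the solutions globally. Theorem \ref{main} answers it for $\alpha>4/3$, which is the range that \cite{OPT} identifies for the first order expansion. For local results at lower regularity, see \cite{OWZ}. To our knowledge, the only global theory for this equation in negative regularity is that of Bringmann, Deng, Nahmod and Yue \cite{BDNY}, which concerns the Gibbs measure and uses its invariance. Without invariance, Gubinelli, Koch, Oh and Tolomeo \cite{GKOT} treat a logarithmically divergent renormalization in dimension two by the $I$-method. Here the divergence is a power.

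Two limitations should be stated. First, one would like the whole range $\alpha>1$, down to the regularity of the Gibbs measure. We do not prove this. Second, for $\sigma\ge0$, \cite{dS} allows sub-Gaussian variables and arbitrary coefficients in $H^\sigma\times H^{\sigma-1}$, so Theorem \ref{main} complements that result rather than containing it. For $\sigma<0$ a Sobolev condition alone is not enough, since the Wick powers may not exist \cite{OOPT}.

We now explain the proof. Put $\eps=3/2-\alpha$. The part $z_N$ of $z$ at frequency $N$ has size $N^\eps$. If the nonlinear part $v$ has energy $A^4$, the term $z_Nv^2$ may increase this energy at rate $N^\eps A^4$. This is too much for the argument of \cite{BT14}. We therefore replace $z_N$ by a wave that propagates in a potential close to $3v^2$. For a \emph{deterministic} potential this can be done with a unitary flow, which preserves the Gaussian bounds on $z_N$ however large the potential is.

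The true potential depends on $z_N$. However, $v$ can be specified up to an error $AN^{-\eps}$ in $L^4_{t,x}$ by about $A^4N^{4\eps}$ bits. By Gaussian isoperimetry, for all these candidates at once, $z_N$ is a small shift away from a wave that behaves as if it were independent of the candidate. The shift has energy $A^4N^{4\eps}\cdot N^{2\eps-1}$, so it can be absorbed in $v$ when $\eps<1/6$. This turns any large bound on the energy into a better one, and we iterate.

Linear evolutions adapted to a potential, which is independent of the high frequencies by construction, were introduced by Bringmann \cite{Br} and developed by Deng, Nahmod and Yue \cite{DNY}. The bit count follows Birman and Solomyak \cite{BS}. As far as we know, the use of entropy and isoperimetry in place of independence, and the resulting descent on the energy, are new.

As in \cite{dS}, the Penrose transform $\mathcal P$, recalled in Section \ref{euclid}, gives a result on $\R^3$. Take $\phi=0$, and set $f^L=\mathcal Pu^L$ and $f^L_{\rm lin}=\mathcal Pz^L$.

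\begin{theorem}\label{second}
Under the assumptions of Theorem \ref{main}, $f^L_{\rm lin}$ is a free wave on $\R\times\R^3$, and $f^L$ is the solution with the same data of
$$(\partial_\tau^2-\Delta_{\R^3})f^L+(f^L)^3-3\,\EE\big[(f^L_{\rm lin})^2\big]f^L=0 .$$
Almost surely, $f^L$ and $f^L_{\rm lin}$ converge as distributions on $\R\times\R^3$, to limits $f$ and $f_{\rm lin}$. The difference $f^L-f^L_{\rm lin}$ converges in $L^4(\R\times\R^3)$, and $f-f_{\rm lin}\in L^q(\R\times\R^3)$ for $4\le q\le6$. In the model case, $f|_{\tau=0}$ is almost surely not square integrable on any ball.
\end{theorem}

\paragraph{Plan of the paper} Section 2 constructs the Wick powers and the local solutions. Section 3 proves an a priori bound that is uniform in $L$, and deduces Theorem \ref{main}. Section 4 treats the Euclidean space. The appendix contains the entropy estimate.

\section{Random data and local solutions on the sphere}

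\subsection{Notation and standard estimates}

Condition \eqref{coef} becomes weaker as $\alpha$ decreases, so we may assume $\alpha<3/2$. We write
$$\alpha=\tfrac43+2\delta,\qquad \eps=\tfrac32-\alpha=\tfrac16-2\delta,\qquad 0<\delta<\tfrac1{12}.$$
By time reversal we only consider $t\ge0$. Fix an integer $T\ge1$, and put $I=[0,T]$ and $D=I\times S^3$. We write $\|\cdot\|_p$ for the norm of $L^p(D)$ and $\nabla$ for the space-time gradient. The notation $X\lesssim X'$ means $X\le CT^mX'$. Here $m$ depends only on $\alpha$, and $C$ only on $\alpha$, $C_0$ and $\phi$, apart from auxiliary exponents that are eventually fixed. The letters $N,M$ denote \emph{scales}, that is, elements of $\{1,8,8^2,\dots\}$. We set
$$\|f\|_{(N)}=\|f\|_\infty+N^{-1}\|\nabla f\|_\infty,\qquad \en(f)(t)=\|f(t)\|_{H^1}+\|\partial_tf(t)\|_{L^2},$$
$$\I F(t)=\int_0^t\Lambda^{-1}\sin((t-s)\Lambda)F(s)\,ds .$$

Let $\E_R$ be the range of $\Pi_R$. Since spherical harmonics are polynomials, $\E_R\cdot\E_{R'}\subset\E_{R+R'}$. By rotation invariance,
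\begin{equation}\label{weyl}
\sum_{n\le R}\sum_k\big(e_{n,k}(x)^2+n^{-2}|\nabla_x e_{n,k}(x)|^2\big)\lesssim R^3 .
\end{equation}
Hence, if $|m(n)|\le n^{-s}$ with $s<3/2$, the kernel $k_x$ of $m(\Lambda)\Pi_R$ satisfies
\begin{equation}\label{kernel}
\|k_x\|_{L^2}+R^{-1}\|\nabla_xk_x\|_{L^2}\lesssim R^{3/2-s}.
\end{equation}

Fix a smooth $\eta$ with $0\le\eta\le1$, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Put $S_N=\eta(\Lambda/N^{1/3})$; note that the cutoff is at frequency $N^{1/3}$. We use the following standard Bernstein, product and Strichartz estimates (see \cite{BGT,Ta,Ka}):
\begin{align}
\|S_Nf\|_{L^\infty}&\lesssim N^{1/4}\|f\|_{L^4},\label{bern}\\
\|fg\|_{H^{-s}}&\lesssim\|\Lambda^{-s'}f\|_{L^\infty}\|g\|_{H^s}\qquad(0<s'<s\le1),\label{prod1}\\
\|fg\|_{H^{1/6}}&\lesssim\|f\|_{W^{1/6,3}}\|g\|_{L^6}+\|f\|_{L^6}\|g\|_{W^{1/6,3}},\label{prod2}\\
\|e^{it\Lambda}f\|_{L^3(I;L^6)}&\lesssim\|f\|_{H^{2/3}}.\label{stri}
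\end{align}
All these facts also hold on $\T^3$. The only other feature of the sphere that we use is the decomposition into cubes described in the appendix, which is obvious on $\T^3$. So we write the proof for $S^3$ only.

Two Gaussian facts are needed. The first is hypercontractivity \cite{Ja}: a polynomial $F$ of degree at most $3$ in Gaussian variables, with values in a Euclidean space, satisfies $(\EE|F|^p)^{1/p}\le C_p(\EE|F|^2)^{1/2}$. The second is the isoperimetric inequality of Borell and Sudakov--Tsirelson \cite{Le}: if $g$ is a standard Gaussian vector in $\R^d$ and $\PP(g\in G)\ge1/2$, then
\begin{equation}\label{iso}
\PP({\rm dist}(g,G)\ge R)\le e^{-R^2/2}.
\end{equation}

\begin{lemma}\label{sup}
Let $F$ be a random $C^1$ function on $D$ whose values are polynomials as above. Suppose that $\EE|F|^2+N^{-20}\EE|\nabla F|^2\le a^2$ at every point. Then $(\EE\|F\|_\infty^p)^{1/p}\lesssim N^\gamma a$ for all $p<\infty$ and $\gamma>0$.
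\end{lemma}

\begin{proof}
For $p>4$, Sobolev's inequality at scale $N^{-10}$ gives $\|F\|_\infty\lesssim N^{40/p}(\|F\|_p+N^{-10}\|\nabla F\|_p)$. Take $p$ large, and use Fubini's theorem and hypercontractivity.
\end{proof}

We only apply this lemma to functions of frequency $O(N)$, for which the very weak condition on $\nabla F$ follows at once from \eqref{weyl}. We shall not mention that condition again.

\subsection{Wick powers of the linear solution}

For a centered Gaussian variable $\zeta$, write $\wick{\zeta^1}=\zeta$, $\wick{\zeta^2}=\zeta^2-\EE\zeta^2$ and $\wick{\zeta^3}=\zeta^3-3\zeta\,\EE\zeta^2$. Let $z_N$ and $z_{<N}$ be the parts of $z$ with $N\le n<8N$ and with $n<N$. Let $g_N$ be the vector of the Gaussians that occur in $z_N$. We write $z_N[g]$ for the free wave obtained when $g_N$ is replaced by a vector $g$. By \eqref{coef} and \eqref{weyl},
\begin{equation}\label{basic}
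\sup_t\en(z_N[g])(t)\lesssim N^{1-\alpha}|g|,\qquad \EE z_N^2+\EE z_{<N}^2\lesssim N^{2\eps}.
\end{equation}
Put $Z_{j,N}=\wick{z_{<8N}^j}-\wick{z_{<N}^j}\in\E_{24N}$. Thus $Z_{1,N}=z_N$ and
$$Z_{2,N}=2z_{<N}z_N+\wick{z_N^2},\qquad Z_{3,N}=3\wick{z_{<N}^2}z_N+3z_{<N}\wick{z_N^2}+\wick{z_N^3}.$$
Finally, put $Y_N=-\I Z_{3,N}$.

\begin{lemma}\label{var}
For $j=1,2,3$, every $t$ and every deterministic $f\in L^2(S^3)$,
$$\EE\langle\wick{z_N^j}(t),f\rangle^2+\EE\langle Z_{j,N}(t),f\rangle^2\lesssim N^{2j\eps-3}\|f\|_{L^2}^2 .$$
\end{lemma}

\begin{proof}
Let $C(x,y)$ be the covariance of $z_N(t)$. That of $\wick{z_N^j}(t)$ is $j!\,C(x,y)^j$. The operator with kernel $C$ has norm $\lesssim N^{-2\alpha}=N^{2\eps-3}$. Moreover, $|C|\lesssim N^{2\eps}$ and $\int C(x,y)^2dy\lesssim N^{4\eps-3}$ by \eqref{weyl}. Schur's test gives the first bound for $j=2,3$. For the second, condition on $z_{<N}$, apply the first bound to $\wick{z_{<N}^i}f$, and use $\EE(\wick{z_{<N}^i})^2\lesssim N^{2i\eps}$.
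\end{proof}

For a triple $\Xi=(z,Z_2,Y)$, set
$$\|\Xi\|=\|\Lambda^{\delta-1/6}z\|_\infty+\|\Lambda^{2\delta-1/3}Z_2\|_\infty+\|\Lambda^{1/2}Y\|_\infty .$$

\begin{proposition}\label{objects}
Almost surely, $\Xi^L=\big(z^L,\wick{(z^L)^2},-\I\wick{(z^L)^3}\big)$ converges for this norm, for every $T$. We call its limit $\Xi=(z,Z_2,Y)$. Also $z^L\to z$ in $C(I;H^\sigma)$ for $\sigma<-\eps$. If $A\ge CT^m$, with suitable constants, then with probability at least $1-1/A$,
\begin{equation}\label{good}
\|z_N\|_{(N)},\ \|z_{<N}\|_{(N)}\le N^{1/6-\delta},\quad \|Y_N\|_{(N)}\le N^{-1/2}\quad\text{for all }N\ge A.
\end{equation}
\end{proposition}

\begin{proof}
Apply Lemma \ref{var} to the kernels in \eqref{kernel}, then Lemma \ref{sup}. For $s<3/2$, all moments of $\|\Lambda^{-s}Z_{j,N}\|_\infty$ are $\lesssim N^{j\eps-s+\gamma}$. Likewise, those of $\|\Lambda^{1/2}Y_N\|_\infty$ and $\|Y_N\|_{(N)}$ are $\lesssim N^{-6\delta+\gamma}$ and $\lesssim N^{-1/2-6\delta+\gamma}$. Those of $\|z_N\|_{(N)}$ and $\|z_{<N}\|_{(N)}$ are $\lesssim N^{\eps+\gamma}$. Markov's inequality with a high moment gives \eqref{good}.

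If $N\le L<8N$, then $\Xi^L$ is the sum of the increments of scale $M<N$ and of one increment of scale $N$, in which the coefficients with $n>L$ are set to zero. This last increment obeys the same bounds. So the series of increments converges to some $\Xi$, and all moments of $\|\Xi^L-\Xi\|$ are $\lesssim L^{-\delta/2}$. The Borel--Cantelli lemma concludes. The same argument applies to $z^L$ in $H^\sigma$.
\end{proof}

\subsection{Local theory}

The function $\psi^L=u^L-z^L$ has Cauchy data $\phi$ and solves
\begin{equation}\label{eqpsi}
\Box\psi^L+(\psi^L)^3+3z^L(\psi^L)^2+3\wick{(z^L)^2}\psi^L+\wick{(z^L)^3}=0 .
\end{equation}
Removing the third component of $\Xi^L$ from $\psi^L$, we obtain a solution $\varphi^L$ of the following problem, with $\Xi^L$ in place of $\Xi$:
\begin{equation}\label{eqphi}
\Box\varphi+\psi^3+3z\psi^2+3Z_2\psi=0,\qquad \psi=Y+\varphi,\qquad(\varphi,\partial_t\varphi)|_{t=0}=\phi .
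\end{equation}
The next statement is the usual first order theory; compare \cite{BT08,OPT}.

\begin{proposition}\label{local}
Almost surely, \eqref{eqphi} has a unique maximal solution in $C([0,T^*);H^{2/3})\cap L^3_{\rm loc}([0,T^*);L^6)$. On compact subintervals of $[0,T^*)$, $\varphi^L\to\varphi$ in these norms. If $T^*<\infty$, then $\psi\notin L^2([0,T^*);L^6)$.
\end{proposition}

\begin{proof}
We have $H^{2/3}\subset W^{1/6,3}\subset L^{18/5}$ and $L^{18/11}\subset H^{-1/3}$. Hence $\|\psi^3\|_{H^{-1/3}}\lesssim\|\psi\|_{L^6}^2\|\psi\|_{W^{1/6,3}}$. For $z\psi^2$, use \eqref{prod1} with $s=1/6$ and then \eqref{prod2}. For $Z_2\psi$, use \eqref{prod1} with $s=1/3$. At each time this gives
$$\|\psi^3+3z\psi^2+3Z_2\psi\|_{H^{-1/3}}\lesssim(1+\|\Xi\|+\|\psi\|_{L^6})^2\,(\|\Xi\|+\|\varphi\|_{H^{2/3}}),$$
together with the corresponding multilinear bounds for differences. Integration over an interval of length $\tau\le1$ gains a factor $\tau^{1/3}$ against the $L^3L^6$ norm. By \eqref{stri}, the contraction principle therefore applies on a time that depends only on $\|\Xi\|$ and on the $H^{2/3}\times H^{-1/3}$ norm of the data. The solution is a locally Lipschitz function of both. Iterating gives the first two claims. If $\psi\in L^2([0,T^*);L^6)$ with $T^*<\infty$, the displayed estimate and Gronwall's lemma bound $(\varphi,\partial_t\varphi)$ in $H^{2/3}\times H^{-1/3}$. The solution then extends beyond $T^*$.
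\end{proof}

\section{Almost sure global solutions on the sphere}

We say that $A$ is \emph{large} if $A\ge CT^m$, for constants $C,m$ as in our convention, taken large enough. In particular they do not depend on $L$.

\begin{theorem}\label{apriori}
If $A$ is large, then for every $L$,
$$\PP\Big(\sup_{t\in I}\|\psi^L(t)\|_{L^6}>A^3\Big)\le C/A .$$
\end{theorem}

Until Section \ref{end} we fix $L$, set the coefficients with $n>L$ to zero, and drop the superscript. Only finitely many $z_N$ are then nonzero.

\subsection{Dictionaries}

Define the energy
$$\mathcal H(v)=\tfrac12\|\partial_tv\|_{L^2}^2+\tfrac12\|\Lambda v\|_{L^2}^2+\tfrac14\|v\|_{L^4}^4,$$
and let $\K_A$ be the set of $v\in C(I;H^1)\cap C^1(I;L^2)$ with $\sup_t\mathcal H(v)\le A^4$. For such $v$, $\sup_t\|v\|_{L^4}\lesssim A$ and $\sup_t\en(v)\lesssim A^2$. Put
$$b(A,N)=A^4N^{2/3+\delta}.$$
Let $[v]_N$ be the truncation of $v$ to the interval $[-N^{5/6},N^{5/6}]$. The following lemma is proved in the appendix, where the dyadic cubes of $D$ are defined.

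\begin{lemma}\label{entropy}
Let $A$ be large and $N\ge A$.
\begin{itemize}
\item[(i)] There is a set $\mathcal N_N\subset\K_A$ with at most $e^{b(A,N)}$ elements, such that every $v\in\K_A$ is within $AN^{-1/6}$ of $\mathcal N_N$ in $L^4(D)$.
\item[(ii)] For every $v\in\K_A$ there is a union $\mathcal B$ of $\lesssim A^4N^{2/3}$ cubes of side $1/N$ such that $\|v-[v]_N\|_{L^4(D\setminus\mathcal B)}\lesssim AN^{-1/6}$.
\end{itemize}
\end{lemma}

We shall write $\psi=v+r$, with $v\in\K_A$ and $r$ a rough correction. To count the possible potentials, we must also keep track of the number of possible $r$. Let $\mathcal F_N$ be the $\sigma$-algebra generated by the $g_M$ with $M<N$. Let $\mathcal R_{A,N}$ be the set of $\rho\in C^1(I;\E_{3N})$ with
$$\|\rho\|_\infty\le N^{1/6},\qquad\|\rho\|_4\le A,\qquad\|\nabla\rho\|_4\le AN^{5/6}.$$

\begin{definition}\label{dict}
A \emph{dictionary of level $A$} consists, for each scale $N\ge A$, of a list of $\mathcal F_N$-measurable random elements of $\mathcal R_{A,N}$. The length of this list is deterministic and at most $e^{b(A,N)}$.

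At a given point of the probability space, the dictionary \emph{describes} $\psi$ if we can write $\psi=v+r$, with $v\in\K_A$ and $\|r\|_{L^\infty(I;L^8)}\le A^{1/2}$, so that for each $N\ge A$ some entry $\rho_N$ of the $N$-th list satisfies
\begin{equation}\label{descr}
\|r-\rho_N\|_4\le AN^{-1/6},\qquad\|(1-S_N)(r-\rho_N)\|_2\le A^2N^{-1/3}.
\end{equation}
\end{definition}

No measurability is required of $v$, of $r$, or of the choice of the entries.

\begin{proposition}\label{descent}
Let $A$ be large and $A'=(2/3)^{1/4}A$. For every dictionary of level $A$, there are a dictionary of level $A'$ and an event of probability at least $1-2/A$ with the following property. On this event, if the first dictionary describes $\psi$, then so does the second.
\end{proposition}

The proof relies on two lemmas with deterministic coefficients. In both, $A$ is large, $N\ge A$, and $g$ is a standard Gaussian vector of the same dimension as $g_N$.

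\subsection{Gaussian waves in a large potential}

\begin{lemma}\label{flow}
Let $v\in\K_A$ and $\rho\in\mathcal R_{A,N}$ be deterministic, and let $q=v+\rho$. There is a linear map $g\mapsto w[g]$, where $w[g]$ is smooth and has frequencies in $[N/2,16N]$, such that
$$\EE\|w[g]\|_{(N)}\lesssim N^{1/6-\delta},$$
$$\EE\|(\Box+3q^2)w[g]\|_2+\EE\,\en(w[g]-z_N[g])(0)\lesssim A^2N^{-\delta}.$$
The map depends measurably on $\rho$, and it vanishes if the coefficients of $z_N$ do.
\end{lemma}

\begin{proof}
\emph{The potential.} Let $V_0=([v]_N+\rho)^2$. Then $0\le V_0\lesssim N^2$, and
$$\|\nabla V_0\|_2\lesssim N^{5/6}\|\nabla v\|_2+A\|\nabla\rho\|_4\lesssim A^2N^{5/6}.$$
Extend $V_0$ in time by reflection, and convolve it in time with a nonnegative mollifier at scale $1/N$. Call the result $V$. We have $\|V-V_0\|_2\lesssim N^{-1}\|\partial_tV_0\|_2$. With $\mathcal B$ given by Lemma \ref{entropy}(ii), we obtain
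\begin{equation}\label{V}
\begin{gathered}
V\ge0,\qquad\|\partial_t^jV\|_\infty\lesssim N^{2+j},\qquad\|\nabla V\|_2\lesssim A^2N^{5/6},\\
\|q^2-V\|_{L^2(D\setminus\mathcal B)}\lesssim A^2N^{-1/6},\qquad\|q^2-V\|_2\lesssim A^2 .
\end{gathered}
\end{equation}

\emph{The unitary flow.} Let $\Pi$ be the projection on the frequencies in $[N/2,16N]$. On its range, define the real symmetric operator
$$\Gamma(t)=(\Lambda^2+3\Pi V(t)\Pi)^{1/2},\qquad N/2\le\Gamma(t)\lesssim N .$$
The solution of $\Gamma X+X\Gamma=X'$ is $X=\int_0^\infty e^{-s\Gamma}X'e^{-s\Gamma}ds$. So $\|X\|\le N^{-1}\|X'\|$, both in operator norm and in Hilbert--Schmidt norm. Differentiating $\Gamma^2$ repeatedly, and using \eqref{weyl} for the second bound, we get
\begin{equation}\label{Gamma}
\|\partial_t^j\Gamma\|\lesssim N^{1+j},\qquad\|\partial_t\Gamma\|_{HS}\lesssim N^{1/2}\|\partial_tV(t)\|_{L^2}.
\end{equation}
Let $\chi=\chi_0(\Lambda/N)$, where $\chi_0$ is a fixed smooth real function, equal to $1$ on $[1,8]$ and supported in $[1/2,16]$. Define $W[g]={\rm Re}\,\chi\xi$, where
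$$i\partial_t\xi=\Gamma\xi,\qquad\xi(0)=z_N[g](0)+i\,\Gamma(0)^{-1}\partial_tz_N[g](0).$$
Then $W[g]$ and $z_N[g]$ have the same Cauchy data at $t=0$. The flow is unitary, so $g\mapsto\xi(t)\in L^2$ has norm $\lesssim N^{-\alpha}$ for every $t$. By \eqref{Gamma} and Bernstein's inequality,
\begin{equation}\label{Wder}
\|\nabla^jW[g]\|_\infty\lesssim N^{\eps+j}|g|\qquad(j\ge0).
\end{equation}
Since $\partial_t^2\xi=-\Gamma^2\xi-i(\partial_t\Gamma)\xi$ and $\chi\Pi=\chi$, we have
$$(\Box+3V)W={\rm Re}\,\big(3[V,\chi]\xi-i\chi(\partial_t\Gamma)\xi\big).$$

To bound the commutator, let $e,e'$ be basis vectors with frequencies $n,n'$. Integration by parts gives
$$(n^2-n'^2)\langle Ve,e'\rangle=\int\nabla_xV\cdot(e'\nabla_xe-e\nabla_xe').$$
As $|\chi_0(n/N)-\chi_0(n'/N)|\lesssim|n-n'|/N$, it follows that
$$N|\langle[V,\chi]e,e'\rangle|\lesssim|\langle\nabla_xV\cdot\nabla_xe/n,\,e'\rangle|+|\langle e\nabla_xV,\,\nabla_xe'/n'\rangle| .$$
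The fields $\nabla_xe'/n'$ are orthogonal and have norm at most $1$. We square, sum over $e'$ by Bessel's inequality, and sum over $e$ with $n\le16N$ by \eqref{weyl}. This yields $\|[V,\chi]\Pi\|_{HS}\lesssim N^{1/2}\|\nabla_xV(t)\|_{L^2}$. Hence, for every orthogonal projection $\pi$ acting on $g$,
\begin{equation}\label{resid}
\EE\|(\Box+3V)W[(1-\pi)g]\|_2\lesssim N^{1/2-\alpha}\|\nabla V\|_2\lesssim A^2N^{-2\delta}.
\end{equation}

\emph{Making the wave small on $\mathcal B$.} Subdivide the cubes of $\mathcal B$ into cubes of side about $N^{-1-\delta/4}$, and fix an integer $j\ge12/\delta$. Consider the linear forms in $g$ given by the derivatives of order less than $j$ of $W[g]$ at the centers of the small cubes. Let $\pi$ be the orthogonal projection on their span. Its rank is $\lesssim b(A,N)$. We set
$$w[g]=W[(1-\pi)g].$$
By Taylor's formula and \eqref{Wder}, $|w[g]|\lesssim N^{\eps-3}|g|$ on $\mathcal B$. Since $\EE|g|\lesssim N^{3/2}$, we get $\EE\|w\|_{L^\infty(\mathcal B)}\lesssim N^{-1}$.

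The standard deviation of a linear form in $g$ equals its norm. So \eqref{Wder} and Lemma \ref{sup} give $\EE\|w\|_{(N)}\lesssim N^{1/6-\delta}$. By \eqref{V},
$$\EE\|(q^2-V)w\|_2\lesssim A^2N^{-1/6}N^{1/6-\delta}+A^2N^{-1}\lesssim A^2N^{-\delta}.$$
Together with \eqref{resid}, this bounds $(\Box+3q^2)w$. Finally, $w[g]-z_N[g]$ has the Cauchy data of $-z_N[\pi g]$. We have $\EE|\pi g|\lesssim b(A,N)^{1/2}$, and
\begin{equation}\label{cost}
N^{1-\alpha}\,b(A,N)^{1/2}=A^2N^{-3\delta/2}.
\end{equation}
So \eqref{basic} gives the last estimate. The set $\mathcal B$ does not depend on $\rho$, and every other step is measurable in $\rho$.
\end{proof}

\subsection{The quadratic term}

\begin{lemma}\label{quad}
Let $\zeta\in C(I;\E_N)$ and $h\in C(I;\E_{3N})$ be deterministic, with $\|\zeta\|_\infty\le N^{1/6-\delta}$. Put
$$P[g]=2\zeta z_N[g]+z_N[g]^2-\EE z_N^2,\qquad\LL[g]f=\I(P[g]\,S_Nf).$$
Then, with operator norms taken from $L^2(D)$,
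$$\EE\|\I(Ph)\|_{(N)}\lesssim N^{-2/3}\|h\|_\infty,$$
$$\EE\|\LL\|_{L^2\to(N)}\lesssim N^{-1/6-\delta},\qquad\EE\|\LL\|_{L^2\to L^2}\lesssim N^{-1/3}.$$
\end{lemma}

\begin{proof}
Lemma \ref{var} gives
\begin{equation}\label{varP}
\EE\langle P(s),f\rangle^2\lesssim N^{2/3-6\delta-3}\|f\|_{L^2}^2 .
\end{equation}
Let $G_{t,x}$ be the kernel of $\Lambda^{-1}\sin(t\Lambda)\Pi_{24N}$. By \eqref{kernel}, $\|G\|_{L^2}+N^{-1}\|\nabla_{t,x}G\|_{L^2}\lesssim N^{1/2}$. For fixed $s$, consider the scalar function and the vector-valued function
$$F_s(t,x)=\langle P(s),h(s)G_{t-s,x}\rangle,\qquad F'_s(t,x)=\big(\langle P(s),e_{n,k}G_{t-s,x}\rangle\big)_{n\le2N^{1/3},\,k}.$$
By \eqref{varP} and \eqref{weyl}, their second moments at each point are $\lesssim N^{-4/3-6\delta}\|h\|_\infty^2$ and $\lesssim N^{-1/3-6\delta}$ respectively. The same bounds hold after applying $N^{-1}\nabla$. Since $G_{0,x}=0$,
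$$\|\I(Ph)\|_{(N)}\le\int_I\|F_s\|_{(N)}ds,\qquad\|\LL f\|_{(N)}\le\int_I\|F'_s\|_{(N)}\|f(s)\|_{L^2}ds .$$
Lemma \ref{sup} and the Cauchy--Schwarz inequality give the first two estimates.

Next, \eqref{varP}, \eqref{kernel} and Lemma \ref{sup} give $\EE\|\Lambda^{\delta-1}P(s)\|_{L^\infty}^2\lesssim N^{-4/3}$. By \eqref{prod1} with $s=1$,
$$\|\LL f(t)\|_{L^2}\le\int_I\|P\,S_Nf\|_{H^{-1}}ds\lesssim N^{1/3}\int_I\|\Lambda^{\delta-1}P(s)\|_{L^\infty}\|f(s)\|_{L^2}ds .$$
This gives the third estimate.
\end{proof}

\subsection{Lowering the level: proof of Proposition \ref{descent}}

\paragraph{Step 1: the shifts.} A \emph{label} at scale $N\ge A$ is a pair $\theta$ formed by an index in the $N$-th list and an element $v^\sharp$ of $\mathcal N_N$. There are at most $e^{2b(A,N)}$ labels. If $\rho$ is the entry with this index, put
$$q=v^\sharp+\rho,\qquad h=S_Nv^\sharp+\rho .$$
Then $\|q\|_4\lesssim A$, and $\|h\|_\infty\lesssim AN^{1/4}$ by \eqref{bern}.

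Condition on $\mathcal F_N$. Then $\rho$ and $\zeta=z_{<N}$ are fixed, while $g_N$ is still a standard Gaussian vector. Define $w[g]$, $P[g]$ and $\LL[g]$ as in the two lemmas. Let $G_\theta$ be the open set of those $g$ for which
\begin{equation}\label{G}
\begin{gathered}
\|w[g]\|_{(N)}+\|z_N[g]\|_\infty<C_1N^{1/6-\delta},\\
\|(\Box+3q^2)w[g]\|_2+\en(w[g]-z_N[g])(0)<C_1A^2N^{-\delta},\\
\|\I(P[g]h)\|_{(N)}<C_1AN^{-5/12},\\
\|\LL[g]\|_{L^2\to(N)}<C_1N^{-1/6-\delta},\qquad\|\LL[g]\|_{L^2\to L^2}<C_1N^{-1/3}.
\end{gathered}
\end{equation}
By Lemmas \ref{flow} and \ref{quad} and Markov's inequality, we can fix $C_1\lesssim1$ so that $G_\theta$ has Gaussian measure at least $1/2$ whenever $\|z_{<N}\|_\infty\le N^{1/6-\delta}$.

Let $\tilde g_\theta$ be the first rational point of $G_\theta$, in a fixed enumeration, such that
\begin{equation}\label{shift}
|\tilde g_\theta-g_N|<3\,b(A,N)^{1/2}.
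\end{equation}
If there is none, set $\tilde g_\theta=0$. This vector is $\mathcal F_{8N}$-measurable. By \eqref{iso}, the probability that $\|z_{<N}\|_\infty\le N^{1/6-\delta}$ and that no such point exists is at most $e^{-9b(A,N)/2}$. We sum this over all labels and all $N\ge A$. It follows that, on an event $E$ of probability at least $1-2/A$, \eqref{good} holds and $\tilde g_\theta$ satisfies \eqref{G} and \eqref{shift} \emph{for every label at every scale}.

Given a label at scale $N$, write $\rho_N,q_N,h_N$ for the functions above. Write $\tilde z_N,w_N,P_N,\LL_N$ for the values of $z_N[\cdot],w[\cdot],P[\cdot],\LL[\cdot]$ at $\tilde g_\theta$. Put $d_N=w_N-z_N$ and
$$y_N[f]=\begin{cases}-3\I(P_Nh_N)-3\LL_N(f-q_N)&\text{if }N\ge A^3,\\0&\text{if }N<A^3.\end{cases}$$
Finally, let $\ell=z_{<N_0}$, where $N_0$ is the smallest scale $\ge A$.

\paragraph{Step 2: the new dictionary.} If $A'\le N<A$, the $N$-th list is $\{0\}$. If $N\ge A$, it has one entry for each choice of labels at all the scales $M\in[A,N)$, namely
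\begin{equation}\label{newrho}
\rho_N'=-\ell+\sum_{A\le M<N}\big(d_M+Y_M+y_M[q_{N/8}]\big).
\end{equation}
This entry is replaced by $0$ when it does not belong to $\mathcal R_{A',N}$. It is $\mathcal F_N$-measurable. The logarithm of the length of the list is at most
$$\sum_{M<N}2b(A,M)\le\frac{2\,b(A,N)}{8^{2/3}-1}=b(A',N).$$
So we have defined a dictionary of level $A'$.

From now on the argument is deterministic. We work at a point of $E$ where the first dictionary describes $\psi=v+r$. At each scale $N\ge A$, we choose the label formed by an entry satisfying \eqref{descr} and by an element of $\mathcal N_N$ within $AN^{-1/6}$ of $v$. Then
\begin{equation}\label{approx}
\|\psi\|_4\lesssim A,\qquad\|\psi-q_N\|_4\le2AN^{-1/6},\qquad\|(1-S_N)(\psi-\rho_N)\|_2\lesssim A^2N^{-1/3}.
\end{equation}
For the last bound we used $\|(1-S_N)v\|_2\lesssim A^2N^{-1/3}$. The new decomposition is $\psi=v'+r'$, where
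$$r'=-\ell+\sum_{N\ge A}d_N+X,\qquad X=\sum_{N\ge A}(Y_N+y_N[\psi]).$$
These sums are finite, so $v'\in C(I;H^1)\cap C^1(I;L^2)$.

\paragraph{Step 3: size of the corrections.} By \eqref{basic}, \eqref{cost}, \eqref{shift} and \eqref{G},
\begin{equation}\label{data}
\sup_t\en(\tilde z_N-z_N)(t)+\en(d_N)(0)\lesssim A^2N^{-\delta}.
\end{equation}
Also $\|\Box d_N\|_2=\|\Box w_N\|_2\lesssim A^2N^{1/6-\delta}$, by \eqref{G} and $\|q_N\|_4\lesssim A$. Hence $\sup_t\en(d_N)\lesssim A^2N^{1/6-\delta}$. The frequencies of $d_N$ are at least $N/2$, and $\|d_N\|_{(N)}\lesssim N^{1/6-\delta}$. By interpolation, for $p\ge2$ and $t\in I$,
\begin{equation}\label{d}
\|d_N(t)\|_{L^p}+N^{-1}\|\nabla d_N(t)\|_{L^p}\lesssim N^{1/6-\delta}\min(1,A^2/N)^{2/p}.
\end{equation}
For $p=4$ the right side is at most $AN^{-1/3-\delta}$. For $p=8$ its sum over $N$ is $\lesssim A^{1/3}$.

If $\|f-q_N\|_2\lesssim AN^{-1/6}$, then \eqref{good} and \eqref{G} give
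\begin{equation}\label{y}
\|Y_N+y_N[f]\|_{(N)}\lesssim\min\big(N^{-\delta},AN^{-1/3-\delta}\big).
\end{equation}
Here we used that $y_N=0$ unless $N\ge A^3$. In particular,
\begin{equation}\label{r}
\|X\|_\infty\lesssim A^{-\delta},\qquad\sup_t\|r'(t)\|_{L^8}\lesssim A^{1/3}.
\end{equation}

\paragraph{Step 4: the energy of $v'$.} We use \eqref{eqpsi}, together with the identities $z+r'=\sum w_N+X$ and $\Box Y_N=-Z_{3,N}$. Expanding $v'^3=(\psi-r')^3$, we find
\begin{align*}
-(\Box v'+v'^3)={}&\sum_{N\ge A}(\Box+3\psi^2)w_N+\sum_{N\ge A}\big(\Box y_N[\psi]+3Z_{2,N}\psi\big)\\
&+3\psi^2X+3\wick{\ell^2}\psi+\wick{\ell^3}-3\psi r'^2+r'^3 .
\end{align*}
We estimate each term in $L^2(D)$. By \eqref{G} and \eqref{approx},
$$\|(\Box+3\psi^2)w_N\|_2\lesssim A^2N^{-\delta}+\|\psi^2-q_N^2\|_2\|w_N\|_\infty\lesssim A^2N^{-\delta}.$$

For the second sum, note that $\|Z_{2,N}\|_\infty+\|P_N\|_\infty\lesssim N^{1/3-2\delta}$. If $N<A^3$, the term has norm $\lesssim AN^{1/3-2\delta}\le A^2N^{-\delta}$. If $N\ge A^3$, then
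$$h_N+S_N(\psi-q_N)=\rho_N+S_N(\psi-\rho_N),$$
so the term equals
$$3P_N(1-S_N)(\psi-\rho_N)+3(z_N-\tilde z_N)(2z_{<N}+z_N+\tilde z_N)\psi .$$
The first part has norm $\lesssim A^2N^{-2\delta}$ by \eqref{approx}. Next, $\|z_N-\tilde z_N\|_2\lesssim A^2/N$ by \eqref{data}, and $\|z_N-\tilde z_N\|_\infty\lesssim N^{1/6}$. Hence $\|z_N-\tilde z_N\|_4\lesssim AN^{-5/12}$, and the second part has norm $\lesssim A^2N^{-1/4}$.

By \eqref{good}, \eqref{approx} and \eqref{r}, the five remaining terms have norms $\lesssim A^{2-\delta}$, $A^{4/3}$, $A^{1/2}$, $A^{5/3}$ and $A$. Altogether,
$$\|\Box v'+v'^3\|_2\lesssim A^{2-\delta}.$$

The Cauchy data of $X$ vanish. So \eqref{good} and \eqref{data} give $\en(v')(0)\lesssim A^{7/6}+A^{2-\delta}$, while \eqref{r} gives $\|v'(0)\|_{L^4}\lesssim A^{1/3}$. Since $\frac d{dt}\mathcal H(v')=\langle\partial_tv',\Box v'+v'^3\rangle$, we conclude that
$$\sup_t\mathcal H(v')^{1/2}\lesssim A^{2-\delta}.$$
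As $A$ is large, $v'\in\K_{A'}$. By \eqref{r}, we also have $\|r'\|_{L^\infty(I;L^8)}\le A'^{1/2}$.

\paragraph{Step 5: the new dictionary describes $\psi$.} If $A'\le N<A$, then \eqref{descr} holds at level $A'$ for $r'$ and the entry $0$, by \eqref{r}.

Let $N\ge A$, and define $\rho_N'$ by \eqref{newrho} with the chosen labels. For $M\le N/8$, all its terms have frequency at most $24M\le3N$. By \eqref{approx}, $\|q_{N/8}-q_M\|_2\lesssim AM^{-1/6}$, so \eqref{y} applies to each $y_M[q_{N/8}]$. With \eqref{good} and \eqref{d}, we obtain
$$\|\rho'_N\|_\infty\lesssim N^{1/6-\delta},\qquad\|\rho'_N\|_4\lesssim A^{1/3},\qquad\|\nabla\rho'_N\|_4\lesssim AN^{2/3}.$$
Hence $\rho'_N\in\mathcal R_{A',N}$, and it is indeed an entry of the new list. Moreover,
$$r'-\rho'_N=\sum_{M\ge N}\big(d_M+Y_M+y_M[\psi]\big)-3\sum_{A^3\le M<N}\LL_Mf,$$
where $f=\psi-q_{N/8}$ satisfies $\|f\|_2\lesssim AN^{-1/6}$.

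The first sum has $L^4$ norm $\lesssim AN^{-1/3}$, by \eqref{d} and \eqref{y}. By \eqref{G}, the second has $L^\infty$ norm $\lesssim A^{-1/2}\|f\|_2$. Therefore
$$\|r'-\rho'_N\|_4\lesssim AN^{-1/3}+A^{1/2}N^{-1/6}.$$

The linear energy estimate gives $\sup_t\|\LL_Mf\|_{H^1}\lesssim M^{1/3}\|f\|_2$. Combining it with the last bound in \eqref{G}, we get
$$\sum_M\|(1-S_N)\LL_Mf\|_2\lesssim\sum_M\min\big(N^{-1/3}M^{1/3},M^{-1/3}\big)\|f\|_2\lesssim N^{-1/6}\|f\|_2 .$$
Hence $\|(1-S_N)(r'-\rho'_N)\|_2\lesssim AN^{-1/3}$.

Each of these two bounds is smaller, by a power of $A$, than what \eqref{descr} requires at level $A'$. As $A$ is large, the proposition follows. \qed

\subsection{Conclusion}\label{end}

\begin{proof}[Proof of Theorem \ref{apriori}]
Put $A_j=(3/2)^{j/4}A$ and fix $J$. The dictionary of level $A_J$ whose lists are all $\{0\}$ describes $\psi$ whenever $\psi\in\K_{A_J}$: take $r=0$. Apply Proposition \ref{descent} $J$ times. Outside an event of probability at most
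$$\PP(\psi\notin\K_{A_J})+\sum_{j\ge1}2/A_j,$$
the function $\psi$ is described at level $A$. In that case $\sup_t\|\psi\|_{L^6}\lesssim A^2$ by Sobolev's inequality, and so $\sup_t\|\psi\|_{L^6}\le A^3$. Since $L$ is fixed, the energy of $\psi$ is almost surely bounded on $I$. Thus $\PP(\psi\notin\K_{A_J})\to0$ as $J\to\infty$, which proves the theorem.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
For each integer $T$, take $A=CT^m$ large, with $m\ge2$. Let $E_T$ be the event that $\sup_{[0,T]}\|\psi^L\|_{L^6}\le A^3$ for infinitely many $L$. By Theorem \ref{apriori} and Fatou's lemma, $\PP(E_T^c)\le CT^{-2}$. So, almost surely, $E_T$ holds for all large $T$.

By Propositions \ref{objects} and \ref{local}, $\psi^L(t)\to\psi(t)$ in $L^2$ for $t<T^*$. On $E_T$, it follows that $\|\psi(t)\|_{L^6}\le A^3$ for $t<\min(T,T^*)$. The last claim of Proposition \ref{local} then forces $T^*>T$. Hence $T^*=\infty$ almost surely, and $\psi=u-z$ grows at most polynomially in $L^6$. Convergence and uniqueness follow from the same two propositions.
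\end{proof}

\section{Almost sure solutions on the Euclidean space}\label{euclid}

For $(\tau,r\omega)\in\R\times\R^3$, with $r\ge0$ and $\omega\in S^2$, set
$$t=\arctan(\tau+r)+\arctan(\tau-r),\qquad R=\arctan(\tau+r)-\arctan(\tau-r).$$
Taking $(R,\omega)$ as polar coordinates on $S^3$, we get a diffeomorphism $\Phi$ from $\R\times\R^3$ onto an open subset of $(-\pi,\pi)\times S^3$. Put $\Omega=\cos t+\cos R\in(0,2]$ and $\mathcal Pu=\Omega\,(u\circ\Phi)$. We use two classical facts; see \cite[Sections 3 and 4]{dS}. The map $\Phi$ pulls the volume of $\R\times S^3$ back to $\Omega^4$ times Lebesgue measure, and
$$(\partial_\tau^2-\Delta_{\R^3})\mathcal Pu=\Omega^3\,(\Box u)\circ\Phi .$$

\begin{proof}[Proof of Theorem \ref{second}]
The equations follow from the last identity and from $\EE(f^L_{\rm lin})^2=\Omega^2\,c^L\circ\Phi$. Convergence as distributions follows from Theorem \ref{main} and Proposition \ref{objects}.

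For $q\ge4$, the change of variables gives
$$\|\mathcal P\psi\|_{L^q(\R\times\R^3)}\le2\|\psi\|_{L^q([-\pi,\pi]\times S^3)}.$$
On $[-\pi,\pi]$ we have $\psi^L\to\psi$ in $L^3L^6\cap L^\infty L^2$, and hence in $L^4L^4$ by interpolation. Also $\psi\in L^\infty L^6$. This proves the claims about $f^L-f^L_{\rm lin}=\mathcal P\psi^L$ and its limit.

In the model case, the law of $u_0$ is rotation invariant. For a ball $U\subset S^3$, the event $u_0\in L^2(U)$ is a tail event. If it had probability one, we could cover $S^3$ by finitely many rotated copies of $U$ and deduce that $u_0\in L^2(S^3)$ almost surely. This is false, since $\sum n^{2-2\alpha}=\infty$. So the event has probability zero, and it remains to use a countable basis of balls.
\end{proof}

\appendix

\section{Appendix: entropy of the energy ball}

We prove Lemma \ref{entropy} by the adaptive subdivision of Birman and Solomyak \cite{BS}. Project the eight faces of $[-1,1]^4$ radially onto $S^3$. This writes $D$ as a union of $8T$ diffeomorphic images of the unit cube of $\R^4$, with disjoint interiors. By a \emph{cube} of $D$ and its side, we mean the image of a dyadic subcube and the side of that subcube.

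For $v\in\K_A$ and a cube $Q$, let $v_Q$ be the mean of $v$ on $Q$, and put $e(Q)=\int_Q|\nabla v|^2$. In dimension four the Poincar\'e--Sobolev inequality is scale invariant:
$$\int_Q|v-v_Q|^4\le Ce(Q)^2 .$$
Put $\kappa=cT^{-1}N^{-2/3}$, where $c$ is a small absolute constant, and call $Q$ \emph{heavy} if $e(Q)>\kappa$. Since $\|\nabla v\|_2^2\le2TA^4$, there are $\lesssim A^4N^{2/3}$ heavy cubes of each given side. For any family of disjoint cubes that are not heavy,
\begin{equation}\label{light}
\sum_Q\int_Q|v-v_Q|^4\le C\kappa\|\nabla v\|_2^2\le\big(\tfrac14AN^{-1/6}\big)^4 .
\end{equation}

\begin{proof}[Proof of (i)]
A cube of side $s$ has $e(Q)\le2A^4s$. Since $N\ge A$ and $A$ is large, heavy cubes have side at least $N^{-6}$. Start from the $8T$ initial cubes, and subdivide heavy cubes until none is left. We obtain a partition of $D$ into $\lesssim A^4N^{2/3}\log N$ cubes, all of side at least $N^{-7}$.

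On each cube of the partition, replace $v$ by $v_Q$ rounded to a multiple of $1/N$. By \eqref{light}, the resulting step function is within $\frac12AN^{-1/6}$ of $v$ in $L^4(D)$. We have $|v_Q|\le|Q|^{-1/4}\|v\|_4\le N^9$. So each cube and each value is chosen among at most $N^C$ possibilities. The logarithm of the number of step functions obtained in this way is therefore $\lesssim A^4N^{2/3}(\log N)^2$, which is at most $b(A,N)$ for $A$ large. For each of these step functions, put into $\mathcal N_N$ one element of $\K_A$ that produces it.
\end{proof}

\begin{proof}[Proof of (ii)]
Let $\mathcal B$ be the union of the cubes of side $1/N$ that are heavy or satisfy $|v_Q|>N^{5/6}$. By Jensen's inequality, the number of cubes of the second kind is $\lesssim N^4N^{-10/3}\|v\|_4^4\lesssim A^4N^{2/3}$. On every other cube of side $1/N$, we have $|v-[v]_N|\le|v-v_Q|$, and \eqref{light} applies.
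\end{proof}

\end{document}
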